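\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Rp}{\mathbb{R}^+}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}

\begin{document}
\title{An attracting basin with boundary of dimension one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a transcendental entire function with an attracting fixed point. Bara\'nski, Karpi\'nska, Mart\'i-Pete, Pardo-Sim\'on, and Zdunik showed that the boundary of the immediate basin has Hausdorff dimension greater than one if the basin is bounded, and also under certain restrictions on the singular values. Using covering results and a harmonic measure estimate, we construct a function for which this dimension equals one. This gives a negative answer, for attracting basins, to a question in Hayman's list. The boundary can even be made null for any given gauge function that is $o(t)$.
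\end{abstract}
\maketitle

\section{Introduction}
Let $f$ be a transcendental entire function, with iterates $f^n$. The largest open set on which these iterates form a normal family is the \textit{Fatou set}, and the rest of the plane is the \textit{Julia set} $J(f)$; we refer to \cite{B93} for background. The \textit{basin} of an attracting fixed point $a$ is
\[\{z: f^n(z)\to a \text{ as } n\to\infty\},\]
and its component $U$ containing $a$ is the \textit{immediate basin}. Every component of the basin is simply connected, so its boundary contains a continuum and has Hausdorff dimension at least $1$.

For rational maps, equality is exceptional. By work of Zdunik \cite{Z} and Przytycki \cite{P}, the boundary of a simply connected immediate basin either is an analytic curve or arc, or has dimension greater than $1$. A question of Hamilton in Hayman's list \cite[Problem 2.76]{HL} asks whether the boundary of a Fatou component of an entire function must have dimension greater than $1$, unless it is a circle or a line. For wandering domains the answer is no. Bishop \cite{Bishop} constructed a transcendental Julia set of dimension $1$ by means of multiply connected wandering domains; see also \cite{BL}, and see \cite{BT} for simply connected wandering domains with smooth boundary.

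For attracting basins, the known results point the other way. Stallard \cite{S} proved that $\dim J(f)>1$ if $f$ is in the Eremenko--Lyubich class $\mathcal B$, and this was strengthened in \cite{BKZ}. Bara\'nski, Karpi\'nska, Mart\'i-Pete, Pardo-Sim\'on, and Zdunik \cite{BKMPZ} proved that $\dim\partial U>1$ in two cases: when $U$ is bounded, and when $f\in\mathcal B$ has infinite degree on $U$ and the singular values of $f|_U$ lie in a compact subset of $U$. They deduced that $\partial U$ is never a smooth or rectifiable curve. Their work leaves open whether $\dim\partial U>1$ always holds. The aim of this paper is to show that it does not.

\begin{theorem}\label{Main}
There is a transcendental entire function with an attracting fixed point such that the boundary of every component of its basin has Hausdorff dimension~$1$.
\end{theorem}

This follows from a more precise result.

\begin{theorem}\label{Gauge}
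Let $\varphi:[0,\infty)\to[0,\infty)$ be continuous and increasing, with $\varphi(t)/t\to0$ as $t\to0$. Then there is a transcendental entire function with an attracting fixed point whose immediate basin $U$ contains $[0,\infty)$, and such that $\partial U$ has zero Hausdorff measure with respect to $\varphi$.
\end{theorem}

Note that we cannot take $\varphi(t)=t$, since a continuum has positive length. We make no claim about the dimension of the whole Julia set, and we do not treat parabolic basins.

Our argument has a parallel in Waterman's work on slow escape in tracts \cite{W}. Where no expansion estimate is available, he replaces it by a uniform lower bound for the harmonic measure of one boundary arc, inserted in a Poisson integral. He then repeats each covering relation as often as is needed before moving to the next. Here we bound lengths rather than rates of escape. At each stage we pull a domain back many times. One arc has harmonic measure bounded below in all the pullbacks, and so a definite proportion of the Green function is lost at each step. This loss allows us to extend the map to a larger disc while keeping the relevant repeller of length zero.

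The function is a limit of successive approximations, in the manner of Eremenko and Lyubich \cite{EL}. The use of high degree to press a Julia set against smooth curves comes from \cite{Bishop}.

The paper is arranged as follows. Section 2 describes the stages of the construction and reduces both theorems to an inductive step. Section 3 contains two covering lemmas, and Section 4 the harmonic measure estimates. Section 5 carries out the inductive step, and Section 6 gives an example with which to start it.

\section{Models and constructing the function}
Fix $\varphi$ as in Theorem~\ref{Gauge}, and let $\HH(E)$ be the infimum of $\sum\varphi(\operatorname{diam}O_i)$ over countable open covers $(O_i)$ of $E$. This content is countably subadditive, has the same null sets as the Hausdorff measure, and vanishes on sets of $\sigma$-finite length. Every set has open neighborhoods of almost the same content.

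We write $\D$ for the unit disc, $D(z,r)$ for an open disc, and $\Rp=[0,\infty)$. Smooth means $C^\infty$, so the Riemann map of a smooth Jordan domain is a diffeomorphism up to the boundary. The \textit{hull} of a compact set is its union with its bounded complementary components. Suppose that a smooth arc leaves a smooth Jordan domain transversally and does not return. To attach a \textit{tooth} along the arc is to add a thin strip around it, so that the result is a smooth Jordan domain whose boundary is orthogonal to the arc at its far end, the \textit{tip}.

\begin{definition}
Let $f$ be holomorphic near a compact set $Q$, and let $\Lambda=\Lambda(f,Q)$ be the set of points whose orbit stays in $Q$. We say that $f$ is \textit{thin} on $Q$ if $f'\ne0$ on $\Lambda$ and there is a positive continuous function $u$ on $\Lambda$ such that
\[\sum_{z\in\Lambda,\ f(z)=w}\frac{u(z)}{|f'(z)|}<u(w),\quad\text{for } w\in\Lambda.\]
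\end{definition}

\begin{lemma}\label{Thin}
Let $f$ be thin on $Q$, and extend $u$ to a positive continuous function on $\mathbb C$. There are $\kappa<1$ and a neighborhood $O$ of $\Lambda$ such that, for all holomorphic $F$ sufficiently close to $f$ on a given neighborhood of $Q$,
\begin{equation}\label{ThinEq}
\sum_{z\in O,\ F(z)=w}\frac{u(z)}{|F'(z)|}\le\kappa u(w),\quad\text{for } w\in O.
\end{equation}
Thinness persists under small perturbations of $f$ and small enlargements of $Q$, and $\Lambda$ has length zero.
\end{lemma}
\begin{proof}
Suppose that $F_n\to f$, that $O_n$ shrinks to $\Lambda$, and that $w_n\to w\in\Lambda$. The $F_n$-preimages of $w_n$ in $O_n$ accumulate only at $f$-preimages of $w$ in $\Lambda$, and at most one tends to each of these. By compactness, this gives \eqref{ThinEq}. Persistence follows, since $\Lambda(F,Q')\subset O$ if $F$ is close to $f$ and $Q'$ lies in a small neighborhood of $Q$.

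By \eqref{ThinEq}, $f$ expands the metric $u|dz|$ near $\Lambda$. So there is $r>0$ such that the inverse branches along orbits in $\Lambda$ are univalent on discs of radius $4r$ and take values in $O$. Cover $\Lambda$ by finitely many discs of radius $r$ centered in $\Lambda$ and pull them back $n$ times. By Koebe's theorem and \eqref{ThinEq}, we obtain a cover of $\Lambda$ whose diameters have sum $O(\kappa^n)$.
\end{proof}

Let $V\subset W$ be Jordan domains and $T\subset\partial W$ a finite set. An \textit{exit} from $z\in\partial V\cap W$ is a path from $z$ to $\infty$ which otherwise avoids $\ol V\cup\Rp$, and which meets $\partial W$ exactly once, at a point of $T$. Finitely many exits can always be made smooth and pairwise disjoint inside $W$, by letting each run parallel to the first earlier one that it approaches.

\begin{definition}\label{Model}
A \textit{model} consists of a polynomial $f$, numbers $x\ge10$ and $\delta\in(0,1)$, a closed disc $K$ centered at $0$ with $\ol\D\subset K\subset D(0,x)$, smooth Jordan domains $V\subset W$, a closed arc $\sigma\subset\partial V$, and a finite set $T\subset\partial W\setminus\ol V$, with the following properties.
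\begin{enumerate}
\item[(M1)] We have $\ol\D\subset V$, $f(V)\subset W$, $f(\partial V\setminus\sigma)\subset\partial W$, $\sigma\cap K=\emptyset$, and $f'\neq0$ on $\partial V$.
\item[(M2)] The segment $x-1+i(-\delta,\delta)$ is a crosscut of $V$. The domain $C$ that it separates from $0$ is the rectangle $(x-1,x+10)\times(-\delta,\delta)$, with its right-hand corners slightly rounded. Further, $[0,x]\subset V$, $\partial C\cap\partial V\subset\sigma$, and
\begin{gather*}
\ol V\setminus\ol C\subset D(0,x),\qquad f(\ol\D\cup[0,x]\cup\ol C)\subset\D,\\
\ol V\cap\partial W\subset\{z\in\partial C: x+3<\re z<x+5\}.
\end{gather*}
\item[(M3)] Let $B$ be the component of $V\cap f^{-1}(\D)$ containing $0$. The critical points in $V$ and the interior points of $\sigma$ are mapped into $B$. The endpoints of $\sigma$ are mapped to points of $\ol V\cap\partial W$ near which $V$ and $W$ coincide. Let $S$ be the set of all these images. Every $z\in S\cap\ol C$ satisfies $\re z<x+5$, and satisfies $|\im z|<\delta/4$ unless $\re z>x+3$.
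\item[(M4)] The map $f$ is thin on $\ol V\setminus\D$.
\item[(M5)] The ray $\Rp$ meets $\partial W$ only once, at a point of $T$. The points of $\ol V\cap f^{-1}(T)$ and the points $x+2\pm i\delta$ have exits avoiding $K$. The points $x+7\pm i\delta$ have exits avoiding $\ol{D(0,x)}$.
\end{enumerate}
We denote by $C^*$ the set of points whose orbit reaches $\ol C$ without leaving $\ol V$.
\end{definition}

Here $K$ is the disc on which the final function is already almost determined, and $W$ will confine the immediate basin within $K$. The map $f:V\to W$ fails to be proper only along $\sigma$, which runs around the long finger $C$. The exits reserve room for the parts of the basin that are created at later stages.

Most of the paper is devoted to the following inductive step.

\begin{proposition}\label{Step}
Given a model and $\varepsilon>0$, there are a compact set $E$ and a second model, marked by tildes, such that $\wt K=\ol{D(0,x)}$, $\wt x\ge x+1$, and
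\begin{enumerate}
\item[(i)] $|\wt f-f|<\varepsilon$ on $K$;
\item[(ii)] $\ol{\wt W}\cap K\subset W$;
\item[(iii)] the $\wt f$-orbit of each point of $E$ stays in $D(0,x)$ and enters $\D$, and
\[\HH\big((\ol{\wt W}\cap K)\setminus E\big)<\HH(C^*)+\varepsilon;\]
\item[(iv)] $\HH(\wt C^*)<\varepsilon$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{Gauge}]
Start from the model in Example~\ref{First} and apply Proposition~\ref{Step} repeatedly, with $\varepsilon=\varepsilon_k$. We obtain models indexed by $k$ and compact sets $E_k$. If the $\varepsilon_k$ are successively chosen small enough, then $f_k$ converges locally uniformly to a nonconstant entire function $f$ such that $f(\ol\D\cup\Rp)\subset\D$ and every orbit starting in some $E_k$ enters $\D$. Indeed, the requirements concerning $[0,x_k]$ and $E_k$ are open conditions on the restriction to $K_{k+1}$, and $f_{k+1}$ satisfies them. Since $f$ is bounded on $\Rp$, it is transcendental. It has an attracting fixed point in $\D$, whose immediate basin $U$ contains $\Rp$, and $E_k\cap\partial U=\emptyset$.

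We claim that $U\cap K_k\subset W_k$. Join $0$ to $z\in U\cap K_k$ by a path $\gamma$ in $U$, and take $n$ with $f^n(\gamma)\subset\D$. For large $l$ we have $f_l^n(\gamma)\subset\D\subset W_l$, and $f_l^j(\gamma)\subset K_l$ for $j\le n$. If $f_l^{j+1}(\gamma)\subset W_l$, then $f_l^j(\gamma)$ cannot meet $\partial V_l$, by (M1), and so lies in $V_l\subset W_l$. Hence $z\in W_l$, and (ii) gives $z\in W_k$.

It follows that $\partial U\cap K_k\subset(\ol W_{k+1}\cap K_k)\setminus E_k$. By (iii) and (iv),
\[\HH(\partial U\cap K_k)<\varepsilon_{k-1}+\varepsilon_k\to0.\]
The discs $K_k$ increase to $\mathbb C$, so $\HH(\partial U)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Main}]
Take $\varphi(t)=t/\log(1/t)$ for small $t$. Then $\dim\partial U\le1$. The boundary of any other component of the basin is mapped into $\partial U$ by an iterate, which is locally bi-Lipschitz off a countable set. The lower bound was noted in the introduction.
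\end{proof}

\section{Covering results}
Our first lemma replaces $f$ by a proper map. It is a version of Carath\'eodory's theorem on approximation by finite Blaschke products, with control of the critical values.

\begin{lemma}\label{Close}
Let $V$ and $\Omega$ be smooth Jordan domains and $\sigma\subset\partial V$ a closed arc. Let $f$ be holomorphic near $\ol V$, mapping $V$ and the interior of $\sigma$ into $\Omega$ and the rest of $\partial V$ into $\partial\Omega$. Let $S$ consist of $f(\sigma)$ and the critical values of $f|_V$. Then, for large $M\in\mathbb N$, there are proper holomorphic maps $F_M:V\to\Omega$ with the following properties.
\begin{enumerate}
\item[(a)] $F_M\to f$ in $C^1$ on compact subsets of $\ol V\setminus\sigma$.
\item[(b)] The critical values of $F_M$ accumulate only on $S$ as $M\to\infty$.
\item[(c)] Suppose that $\ol\D\cup[1,t)\subset\Omega$ and $t\in\partial\Omega$. Let $\tau$ be a smooth crosscut of $V$ ending transversally at two interior points of $\sigma$, with $f(\ol\tau)\subset\D$. Then $\tau$ can be altered, within distance $o(1)$ of its ends, to a crosscut $\tau_M$ consisting of a middle arc that $F_M$ maps into $\D$ and two end arcs that $F_M$ maps diffeomorphically onto $[1,t]$.
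\end{enumerate}
\end{lemma}
\begin{proof}
Map $V$ and $\Omega$ conformally onto the upper half-plane, sending to $\infty$ boundary points outside $\sigma$ and $S$, respectively. Then $\sigma$ becomes a compact interval $I$, and $f$ becomes a self-map $h$ of the half-plane which extends meromorphically to $\widehat{\mathbb C}\setminus I$. Its Nevanlinna representation is
\[h(z)=r(z)+\int_{\mathbb R}\frac{v(s)}{s-z}\,ds.\]
Here $r$ is a real rational function with no poles in $I$ and with $\im r\geq0$ in the half-plane. The function $v$ is smooth, equals $\pi^{-1}\im h$ on $I$, and vanishes elsewhere. Let $F_M$ correspond to the proper self-map
\[h_M(z)=r(z)+\frac1M\sum_{k\in\mathbb Z}\frac{v(k/M)}{k/M-z}.\]
Then $h_M\to h$ locally uniformly in $\widehat{\mathbb C}\setminus I$, which gives (a).

Let $\im z>0$ and $y=\re z$. The function
\[s\mapsto\frac{v(s)-v(y)}{s-z}=\frac{v(s)-v(y)}{s-y}\cdot\frac{s-y}{s-z}\]
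has uniformly bounded variation, since both factors are bounded and have this property. So its Riemann sums approximate its integral to within $O(1/M)$. Summing and integrating symmetrically, we have $\sum_k(k-Mz)^{-1}=-\pi\cot\pi Mz$ and $\int(s-z)^{-1}ds=i\pi$. Hence
\begin{equation}\label{Cot}
h_M(z)=h(z)-\pi v(\re z)(\cot\pi Mz+i)+O(1/M),
\end{equation}
uniformly in the upper half-plane. The lower half-plane is covered by symmetry.

Suppose that (b) fails. Then, along a subsequence, there are critical points $z_M\to y_0$, with $\im z_M>0$, whose values stay away from $S$. We must have $y_0\in I$, and so $v(\re z_M)(\cot\pi Mz_M+i)$ stays away from $0$.

If $v(y_0)>0$, then $M\im z_M$ is bounded. A subsequence of $h_M(z_M+\zeta/M)$ therefore converges to a translate of
\[e(\zeta)=\re h(y_0)-\pi v(y_0)\cot\pi\zeta.\]
This is impossible, since $e$ has no critical points.

If $v(y_0)=0$, then $z_M=k_M/M+d_M$, where $k_M\in\mathbb Z$, $Md_M\to0$, and the numbers $A_M=v(k_M/M)/(Md_M)$ stay away from $0$. By \eqref{Cot},
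\[\frac{h_M(k_M/M+d_M\zeta)-h(y_0)}{A_M}\to-\frac1\zeta,\quad\text{for }|\zeta-1|<\tfrac12.\]
The limit has no critical point at $1$, which is again a contradiction.

For (c), let $y_0$ correspond to an end of $\tau$, so that $v(y_0)>0$, and choose integers $k_M$ with $k_M/M\to y_0$. Then $h_M((k_M+\zeta)/M)\to e(\zeta)$, and $e$ is a covering map from the closed half-plane onto the closed half-plane (with $\infty$) minus $h(y_0)$. By \eqref{Cot}, there is $A$ such that, for large $M$, all points near $\tau$ with $\im z\ge A/M$ are mapped into the set corresponding to $\D$. Consider an arc running from $t$ to $1$ along the real axis, and then within $\D$ to the image of this end of $\tau$. Its lift under $e$ runs from $\mathbb R$ to $i\infty$. A compact piece of this lift, extending beyond the preimage of $1$ and above height $A+1$, persists as a lift under $F_M$. Join it to $\tau$ above height $A/M$, do the same at the other end, and remove loops from the middle arc.
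\end{proof}

The second lemma extends a map along arcs. It is a quasiconformal form of the method of exposing boundary points of Forstneri\v c and Wold \cite{FW}. We use the following standard fact \cite{A}. If Beltrami coefficients are supported in a fixed disc, are bounded by some $k<1$, and tend to $0$ almost everywhere, then the normalized solutions tend to the identity locally uniformly.

\begin{lemma}\label{Teeth}
Let $F$ be holomorphic near a compact set $A$. Let $s_1,\dots,s_l$ be disjoint smooth arcs, each meeting $A$ only at its initial point, where $F'\neq0$. Let $s_j^*$ be a smooth arc that begins with the image of an initial piece of $s_j$. Then there are homeomorphisms $\Theta$ of $\mathbb C$, arbitrarily close to the identity on compact sets, and maps $\widehat F$ holomorphic near $\Theta(A\cup\bigcup s_j)$, with the following properties. On a fixed neighborhood of $A$, the map $\Theta$ is conformal and $\widehat F\circ\Theta=F$. Also, $\widehat F$ is univalent near each $\Theta(s_j)$ and maps it onto $s_j^*$.
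\end{lemma}
\begin{proof}
Restrict $F$ to a small neighborhood of $A$. Extend it to a smooth map $G$ which, near each $s_j$, is an orientation preserving diffeomorphism taking $s_j$ to $s_j^*$. Restrict the Beltrami coefficient of $G$ to the $\eta$-neighborhood of the arcs, and let $\Theta$ be the normalized solution. Then $\widehat F=G\circ\Theta^{-1}$ is as required, and $\Theta$ tends to the identity as $\eta\to0$.
\end{proof}

\section{Pullbacks and harmonic measure}
Fix a model and $\varepsilon>0$. In this section $f^{-1}$ denotes the preimage in $\ol V$. Let $a$ be the fixed point of $f$ in $\D$. For a smooth Jordan domain $\Omega\ni a$, let $\psi_\Omega:\Omega\to\D$ be a Riemann map with $\psi_\Omega(a)=0$, and put
\[g_\Omega=-\log|\psi_\Omega|,\qquad p_\Omega=|\psi_\Omega'|.\]
On $\partial\Omega$, the function $p_\Omega$ is the inward normal derivative of the Green function $g_\Omega$.

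Let $\Lambda_n$ be the set of $z$ with $z,f(z),\dots,f^n(z)\in\ol V\setminus\D$. These compact sets decrease to $\Lambda=\Lambda(f,\ol V\setminus\D)$. Define
\[\sigma_0=\sigma\setminus\{z\in\partial C:\re z>x+1\},\qquad \sigma_1=[x+8,x+9]+i\delta,\]
\[P=\Lambda\cup\bigcup_{j\ge0}f^{-j}(\sigma_0).\]
Since $f^{-j}(\sigma_0)\subset\Lambda_j$, the set $P$ is compact, and $P=\sigma_0\cup f^{-1}(P)$. By (M2) and (M3), $P$ is disjoint from $S\cup\ol\D\cup\partial W$. So $f^{-1}(P)$ lies in $V$ and contains no critical points, and
\[\LL u(w)=\sum_{z\in f^{-1}(w)}\frac{u(z)}{|f'(z)|}\]
defines a positive operator on the continuous functions on $P$. As $f^{-j}(P)\subset\Lambda_j$, Lemma~\ref{Thin} gives
\begin{equation}\label{Summable}
\sum_{j\ge0}\|\LL^j\|<\infty.
\end{equation}

Let $B_0$ be the component of $V\cap f^{-1}(B)$ containing $0$. It is forward invariant and, by (M3), it contains $B$ and all points of $V$ near $\sigma$. By Harnack's inequality, there is $c_1\in(0,1)$ such that every positive harmonic function $H$ in $\D$ satisfies $H\ge c_1H(a)$ on $f(\sigma_1)$. With $\omega$ denoting harmonic measure, put
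\[c=c_1\,\omega(a,\sigma_1,B_0)>0,\qquad\theta=1-c^2.\]

We now construct the pullbacks. We regard $[x+10,\infty)$ as an exit from $x+10$, in addition to the exits in (M5). Choose $n_0$ with $\HH(\Lambda_{n_0})<\varepsilon/3$. Then choose a compact neighborhood $\mathcal N$ of the parts of these exits in $\ol W$, disjoint from $P\cup S\cup\sigma_1\cup K$, and so small that
\begin{equation}\label{SmallN}
\HH\Big(\bigcup_{j=0}^{n_0}f^{-j}(\mathcal N)\Big)<\varepsilon/3,
\end{equation}
where $f^{-0}(\mathcal N)=\mathcal N$.

Put $\Omega_0=W$, $V_0=V$, and $T_0=T$. Suppose that $V_n\subset\Omega_n$ and $T_n$ are given, with exits from the points of $f^{-1}(T_n)$ and from the five points
\begin{equation}\label{Five}
x+2\pm i\delta,\qquad x+7\pm i\delta,\qquad x+10.
\end{equation}
Make these exits disjoint inside $\Omega_n$, keeping fixed those from the last three points. Attach a tooth to $V_n$ along each exit, with its tip just before the exit reaches $\partial\Omega_n$. Call the resulting domain $\Omega_{n+1}\subset\Omega_n$ and the set of tips $T_{n+1}$, and let
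\[V_{n+1}=V\cap f^{-1}(\Omega_{n+1})\subset V_n.\]

By induction, $B_0\subset V_n$ for all $n$, so $\Omega_{n+1}$ coincides with $W$ near $S$. An isotopy shrinking $W$ to $\Omega_{n+1}$ and fixing a neighborhood of $S$ lifts to $V$, because $f$ is a covering over $W\setminus S$. Thus $V_{n+1}$ is a smooth Jordan domain. Its boundary contains $\sigma$, and the rest of its boundary is mapped into $\partial\Omega_{n+1}$.

The points \eqref{Five} keep their exits. From a point of $f^{-1}(T_{n+1})$, we obtain an exit by lifting the short arc from the tip to $T_n$ and then following an old exit. So the construction continues. We can keep all teeth inside $\mathcal N$, and the exits continue to avoid the discs specified in (M5).

As the teeth become thinner, $g_{\Omega_{n+1}}-g_{V_n}$ tends to $0$. This function is harmonic in $V_n$ and vanishes on $\partial V_n$ outside $\mathcal N$. By the reflection principle, applied in the disc, we can therefore arrange that
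\begin{equation}\label{ThinTeeth}
g_{\Omega_{n+1}}\le\Big(1+\frac{c}{n+1}\Big)g_{V_n}\quad\text{at all points of $\ol V_n$ near $P$.}
\end{equation}

We record how $P$ lies in these domains. For $n>j$, the set $f^{-j}(\sigma_0)$ is contained in $\partial\Omega_n\cap\partial V_n$, and all these domains coincide in a neighborhood of it that depends only on $j$. On the other hand, let $r=\operatorname{dist}(P,S\cup\ol\D\cup\partial W)$. Since $S\cup\ol\D$ is forward invariant, for $w\in P$ all branches of $f^{-n}$ are univalent on $D(w,r)$ and take values in $\Omega_n\setminus S$. By Koebe's theorem,
\begin{equation}\label{Deep}
\operatorname{dist}(z,\partial\Omega_n\cup S)\ge\frac{r}{4|(f^n)'(z)|},\quad\text{for } z\in f^{-n}(P)\subset\Omega_n.
\end{equation}

Let $E^*$ be the open set of points whose orbit stays in $V\setminus\ol C$ and enters $\D$.

\begin{lemma}\label{Content}
For $N>n_0$ we have $\HH(\ol\Omega_N\setminus E^*)<\HH(C^*)+\varepsilon$.
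\end{lemma}
\begin{proof}
Let $z\in\ol\Omega_N\setminus E^*$. If none of $z,\dots,f^{n_0}(z)$ lies in $\mathcal N$, then they all lie in $\ol V$. If also $z\notin\Lambda_{n_0}$, then the orbit enters $\D$, and so it must first meet $\ol C\cup\partial V$. By (M1) and (M2), it meets $\ol C\cup\sigma$. The preimages of $\sigma$ have $\sigma$-finite length, so the result follows from \eqref{SmallN} and the choice of $n_0$.
\end{proof}

The next lemma is where the lower bound on harmonic measure enters.

\begin{lemma}\label{Loss}
For $N\ge1$ we have
\begin{align}
\sum_{z\in f^{-N}(w)}g_{\Omega_N}(z)&\le\theta^Ng_W(w),&&\text{for } w\in P,\label{Loss1}\\
\LL^jp_{\Omega_N}(w)&\le\theta^jp_{\Omega_1}(w),&&\text{for } w\in\sigma_0,\ j<N.\label{Loss2}
\end{align}
\end{lemma}
\begin{proof}
Let $w\in\Omega_n\setminus(S\cup\D)$, and let $H$ be the Green function of $\Omega_n$ with pole $w$. Apply the Poisson--Jensen formula to $H\circ f$ in $V_n$, at the point $a=f(a)$:
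\[g_{\Omega_n}(w)=H(a)=\sum_{z\in f^{-1}(w)}g_{V_n}(z)+\int_\sigma H(f(\zeta))\,\omega(a,d\zeta,V_n).\]
Since $B_0\subset V_n$, the integral over $\sigma_1$ is at least $cH(a)$. Hence, by \eqref{ThinTeeth},
\[\sum_{z\in f^{-1}(w)}g_{\Omega_{n+1}}(z)\le\theta g_{\Omega_n}(w),\quad\text{for $w\in\ol\Omega_n$ near $P$.}\]
Iterating gives \eqref{Loss1}. Iterating $j$ times and taking normal derivatives on $\sigma_0$ gives \eqref{Loss2}, since $p_{\Omega_{N-j}}\le p_{\Omega_1}$ there.
\end{proof}

For a given $N$, apply Lemma~\ref{Close} to $f:V_N\to\Omega_N$. The maps $F_M$ have many new preimages near $\sigma$, and we need to weigh those near $\sigma_0$. Fix a compact neighborhood $O_0$ of $\sigma_0$ disjoint from $\sigma_1\cup f^{-1}(P)$. For $w\in P$, put
\[m(w)=\limsup_{\substack{M\to\infty\\ w'\to w}}\ \sum_{\substack{z\in O_0\cap\ol V_N\\ F_M(z)=w'}}\frac{p_{V_N}(z)}{|F_M'(z)|}.\]
This function is upper semicontinuous.

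\begin{lemma}\label{Key}
If $N$ is large enough, then there is a positive continuous function $u$ on $P$ such that $\LL u+m<u$ on $P$ and $u<p_{V_N}$ on $\sigma_0$.
\end{lemma}
\begin{proof}
We first prove that
\begin{align}
m(w)&\le(1-c)p_{\Omega_N}(w)-\LL p_{V_N}(w),&&\text{for } w\in P\cap\partial\Omega_N,\label{m1}\\
m(w)&\le2g_{\Omega_N}(w)/\operatorname{dist}(w,\partial\Omega_N\cup S),&&\text{for } w\in P\cap\Omega_N.\label{m2}
\end{align}

For \eqref{m1}, use $\psi_{V_N}$ and $\psi_{\Omega_N}$ to turn $f$ and $F_M$ into self-maps $b$ and $b_M$ of $\D$, and let $\zeta=\psi_{\Omega_N}(w)$. Let $\mu$ be the measure on $\partial\D$ whose Poisson integral is $(1-|b|^2)/|\zeta-b|^2$, and define $\mu_M$ similarly. Then $\mu_M\to\mu$ weakly. Since $b_M$ is a finite Blaschke product, $\mu_M$ consists of masses $1/|b_M'|$ at the preimages of $\zeta$.

The measure $\mu$ has total mass $1$, because $b(0)=0$. It has masses $1/|b'|$ at the points corresponding to $f^{-1}(w)$, and their sum is $\LL p_{V_N}(w)/p_{\Omega_N}(w)$. By the definition of $c$, it gives mass at least $c$ to $\psi_{V_N}(\sigma_1)$. This proves \eqref{m1} if $w'$ is kept equal to $w$. By Lemma~\ref{Close}(b) and symmetry, for large $M$ all inverse branches of $b_M$ are univalent in a fixed disc about $\zeta$. By Koebe's theorem, passing from $w$ to $w'$ moves the preimages by $o(1)$ and multiplies each term by $1+o(1)$. So \eqref{m1} holds.

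For \eqref{m2}, let $d<\operatorname{dist}(w,\partial\Omega_N\cup S)$. For large $M$ and $w'$ near $w$, all branches of $F_M^{-1}$ are defined on $D(w',d)$. By Schwarz's lemma,
\[\frac{p_{V_N}(z)}{|F_M'(z)|}\le\frac{1-|\psi_{V_N}(z)|^2}{d}\le\frac{2g_{V_N}(z)}{d},\quad\text{if } F_M(z)=w'.\]
As $F_M$ is proper, the sum of $g_{V_N}$ over these points is the Green function of $\Omega_N$ evaluated at $w'$ and $F_M(a)$. This tends to $g_{\Omega_N}(w)$, which proves \eqref{m2}. In particular, $m$ is finite, and hence bounded.

Next, \eqref{m2}, \eqref{Deep}, and \eqref{Loss1} give $\LL^Nm\le(8/r)\theta^Ng_W$ on $P$. So, by \eqref{Summable}, we have $\sum_{j\ge N}\LL^jm=O(\theta^N)$, with a constant independent of $N$. For $j<N$ we use \eqref{m1} on $f^{-j}(\sigma_0)$. This gives, on $\sigma_0$,
\begin{equation}\label{Total}
\sum_{j\ge0}\LL^jm\le(1-c)p_{\Omega_N}+\sum_{j=1}^{N-1}\LL^j(p_{\Omega_N}-p_{V_N})+O(\theta^N).
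\end{equation}

Fix $j\ge0$. The functions $g_{\Omega_N}$ decrease with $N$. So, for $N>j$, the differences $g_{\Omega_N}-g_{\Omega_{N+1}}$ are nonnegative harmonic functions that tend to $0$ in a fixed one-sided neighborhood of $f^{-j}(\sigma_0)$ and vanish on the common boundary. Their normal derivatives therefore tend to $0$ uniformly on $f^{-j}(\sigma_0)$. By \eqref{ThinTeeth}, the same holds for $p_{\Omega_N}-p_{V_N}$.

By \eqref{Loss2}, the $j$th term of the sum on the right of \eqref{Total} is $O(\theta^j)$, uniformly in $N$. Hence the right-hand side of \eqref{Total} is $(1-c)p_{V_N}+o(1)$. Since $B_0\subset V_N$, the functions $p_{V_N}$ have a positive lower bound on $\sigma_0$. Thus, for large $N$,
\[\sum_{j\ge0}\LL^jm<p_{V_N}\quad\text{on }\sigma_0.\]
Finally, take continuous functions $m_k>m$ decreasing to $m$. By \eqref{Summable} and compactness, this inequality still holds for some $m_k$. Then $u=\sum_j\LL^jm_k$ satisfies $u=\LL u+m_k$, as required.
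\end{proof}

\section{Extending a model}
We now prove Proposition~\ref{Step}. We first make the map proper. We then move the exits out of $\ol{D(0,x)}$. Finally, we discard the far part of $C$ and put a longer and thinner finger in its place.

\begin{proof}[Proof of Proposition~\ref{Step}]
Fix $N$ as in Lemmas~\ref{Content} and \ref{Key}, and write $\Omega=\Omega_N$. Choose a compact set $E\subset E^*$ such that
\begin{equation}\label{ChooseE}
\HH(\ol\Omega\setminus E)<\HH(C^*)+\varepsilon.
\end{equation}
Let
\[\tau=x+1+i(-\delta,\delta),\qquad R=[x,x+6]\times[-\delta/2,\delta/2].\]
Choose compact connected sets $Y_0\subset B$ and $Y\subset V_N$, on the same side of $\tau$ as $0$, as follows. The interior of $Y_0$ contains $\ol\D\cup[0,x]$ and $S\setminus\{z\in\ol C:\re z>x\}$. The interior of $Y$ contains $Y_0$ and the forward orbit of $E$. All the maps below will be as close as we like to $f$ on $K\cup Y\cup R$. This will give (i) and, by (M2), the first part of (iii).

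\medskip\noindent\textit{Step 1: a proper map.}
Let $\chi$ be a smooth cut-off function equal to $1$ near $\sigma$. Take its support so close to $\sigma$ that it avoids $K\cup Y\cup R\cup f^{-1}(P)$ and the critical points of $f$, that its image under $f$ avoids $\mathcal N$, and that it meets $\partial V_N$ only within an arc $\sigma^+$ disjoint from $K$. Put $\Xi=\sigma^+\cup[x+10,\infty)$, and define $G$ on $\mathbb C\setminus\Xi$ by
\[G=f+\chi\cdot(F_M-f)\ \text{ in } V_N,\qquad G=f\ \text{ elsewhere.}\]
By Lemma~\ref{Close}(a), the Beltrami coefficient of $G$ tends to $0$ uniformly as $M\to\infty$. The normalized solution $\Phi$ thus tends to the identity, and it is conformal in a fixed neighborhood of $P\cup K\cup Y\cup R$.

By Mergelyan's theorem applied to $\psi_\Omega/\psi_\Omega'$, there is a polynomial $q$ which, as a vector field, points strictly out of $\Omega$ along $\partial\Omega$. For small $s>0$, the map $\iota(z)=z-sq(z)$ is univalent on a large disc, in which we work, and $\iota(\ol\Omega)\subset\Omega$. Put
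\[\Theta=\iota\circ\Phi,\qquad F=G\circ\Theta^{-1}.\]
Then $F$ is holomorphic off $\Theta(\Xi)$.

Given $s$, move $\partial\Omega$ slightly inwards along its normals, to obtain a domain $W'$ that still contains $\iota(\ol\Omega)\cup f(Y)$. Let $T'\subset\partial W'$ correspond to $T_N$. Then take $M$ large, and adjust $W'$ slightly so that $\partial W'$ contains no critical value of $F|_{\Theta(V_N)}$. Let $V'$ be the component of $\Theta(V_N)\cap F^{-1}(W')$ containing $0$. The boundary values of $G|_{V_N}$ are within $o(1)$ of $\partial\Omega$. Hence $F:V'\to W'$ is a proper map of smooth Jordan domains, and
\[Y\cup R\subset V',\qquad\ol{V'}\subset\Theta(V_N)\subset W'.\]
Its critical values are as close as we like to $S$. The set $\Theta(\Xi)$ is connected, reaches the edge of our large disc, and avoids $K\cup\ol{V'}$. So $F$ is holomorphic near the hull $A$ of $K\cup\ol{V'}$.

Let $\tau_M$ be given by Lemma~\ref{Close}(c), where $t$ is the real point of $T_N$. Then $\xi=\Theta(\tau_M)\cap V'$ is a crosscut of $V'$ close to $\tau$. Its middle arc is mapped into $\D$, and its end arcs onto $[1,t']$, where $t'$ is the real point of $T'$. Let $V^-$ be the component of $V'\setminus\xi$ containing $0$, so that $Y\subset V^-$. Let $W^+$ be the part of $W'$ separated from $0$ by the vertical crosscut through $x+5/2$. It consists, approximately, of the far part of $C$ and the teeth at $x+7\pm i\delta$ and $x+10$. Its closure is disjoint from $\ol{V^-}$.

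We claim that \textit{$F$ is thin on $Q=\ol{V^-}\setminus\D$ if $s$ is small and $M$ is large.} Consider any sequence of choices with $s\to0$ and $M\to\infty$. A limit of $F$-orbits in $Q$ is a sequence in $\ol V\setminus\D$ which avoids $\sigma\setminus\sigma_0$ and follows $f$ until it meets $\sigma$. Its first point therefore lies in $P$. So the sets $\Lambda(F,Q)$ accumulate only on $P$.

Extend the function $u$ of Lemma~\ref{Key} continuously, and let $w'\in\Lambda(F,Q)$ tend to $w\in P$. The preimages of $w'$ in $\Lambda(F,Q)$ accumulate only on $\sigma_0$ and at points of $\ol V\cap f^{-1}(w)$, with at most one tending to each of the latter. Near $P$ we have $\Theta'\to1$. Near $\sigma_0$ we have $G=F_M$ and $u\circ\Theta<p_{V_N}$ in $V_N$. Hence
\[\limsup\sum_{z\in\Lambda(F,Q),\ F(z)=w'}\frac{u(z)}{|F'(z)|}\le\LL u(w)+m(w)<u(w),\]
and the claim follows by compactness.

Next, we claim that \textit{each $z\in\ol{V^-}\cap F^{-1}(T')$ has an exit, relative to $V'$, $W'$, and $T'$, that avoids $K\cup W^+$.} Lift the short normal from $F(z)$ to $T_N$, which is far from the critical values. This leads from $z$ to $\Theta(\partial V_N)$, outside $\ol{V'}$. By the choice of $\chi$ and Lemma~\ref{Close}(a), the lift either ends at a point of $\Theta(f^{-1}(T_N))$ or lies within $o(1)$ of $\Theta(\sigma_0)$. In the first case, follow the image under $\Theta$ of the old exit. In the second case, run along the outside of $\Theta(\sigma)$ to the image of the exit from one of the points $x+2\pm i\delta$, and follow that. There is room to do so in $W'$, since $\iota(\ol\Omega)\subset W'$. In both cases, on arriving near a tip of $\Omega$, pass through the corresponding point of $T'$ and continue along the old exit. This proves the claim.

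The remaining points of $\ol{V'}\cap F^{-1}(T')$ are joined to $\Theta(\Xi)$ by such lifts. So $A$ coincides with $\ol{V'}$ near every point of $\ol{V'}\cap F^{-1}(T')$.

\medskip\noindent\textit{Step 2: moving the exits.}
Choose $\rho$ with $\ol W\subset D(0,\rho)$, and put $\wt x=\rho+10$. We apply Lemma~\ref{Teeth} twice. Each time, we take one target arc at each point of $T'$, and one source arc at each of its preimages in $\ol{V'}$. We attach very thin teeth to $W'$ along the target arcs, and we attach their univalent lifts to $V'$, after it has been moved by the homeomorphism of the lemma. The result is again a proper map, with the same critical values and with $\ol{V'}\subset W'$. We keep the notation $F,V',W',T',t',W^+,A$ for the new objects. We also prolong $\xi$ along the lifts of the real axis, and define $V^-$ as before.

In the first application, the source arcs are short. The target arc at $t'$ is the real segment ending at $\wt x+11$. The other target arcs are disjoint, follow the exits, and end on the circle $|z|=\rho$. They avoid $K\cup\Rp$, and the two that leave $W^+$ avoid $\ol{D(0,x)}$. The exits found in Step 1 are rerouted through the new teeth.

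In the second application, the target arcs are short and radial. At points of $\ol{V^-}$ other than the ends of $\xi$, the source arcs follow disjoint exits until they are very close to the circle $|z|=\rho$. These exits avoid $A$, since they lead to $\infty$. The other source arcs are short.

We now have the following properties.
\begin{enumerate}
\item[(1)] $\ol{W'}\cap K\subset\Omega$, and $\ol{V^-}\subset D(0,\rho+1)\cap W'\setminus\ol{W^+}$. Also, $\ol\xi$ is close to $\tau$, and so avoids $\ol{D(0,x)}$.
\item[(2)] The points of $\ol{V^-}\cap F^{-1}(T')$, other than the ends of $\xi$, have exits avoiding $\ol{D(0,x)}\cup W^+$.
\item[(3)] There are simple paths $\gamma^\pm$ from $x+7$ to $\infty$ which otherwise avoid each other and $\ol{D(0,x)}\cup\Rp$. They start vertically up and down, run through $W^+$ to points of $T'$, and then stay outside $\ol{W'}$.
\item[(4)] $F$ is thin on $\ol{V^-}\setminus\D$.
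\end{enumerate}
The paths in (3) come from the exits at $x+7\pm i\delta$. To see (4), note that the second set of teeth of $V'$ is mapped outside $\ol{V'}$. The first set is mapped into a set that meets $\ol{V'}$ only in the second set. So an orbit that stays in $\ol{V'}$ avoids all the new teeth, and Lemma~\ref{Thin} applies.

\medskip\noindent\textit{Step 3: the new finger.}
The hull of $K\cup\ol{V^-}\cup R$ does not meet $(x+6,\infty)$. The map $F$ is holomorphic near it, and $F(R)\subset\D$. By Mergelyan's theorem, there is a polynomial $\wt f$ that is as close as we like to $F$ near this hull and maps $[x+6,\wt x+10]$ into $\D$. The boundary of $V^-$ consists of an arc mapped into $\D$ and of lifts of $[1,t']$ and $\partial W'$ that contain no critical points. Replace these by the nearby lifts under $\wt f$. Then (1)--(4) hold for $\wt f$.

Choose $\delta/4<\delta_1<\delta_2<\delta/2$ so that no critical value $w$ of $\wt f$ has $\delta_1\le|\im w|\le\delta_2$. For small $\wt\delta>0$, let
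\[Z=\{z: x<\re z<\wt x+10,\ |\im z|<d(\re z)\},\]
with its right-hand corners rounded. Here $d$ is smooth and nonincreasing, and it equals $\delta_1$ up to $x+5$ and $\wt\delta$ from $x+6$ onwards. If $\wt\delta$ is small, then $\ol Z\subset W'$ and $\wt f(\ol Z)\subset\D$. Let $\wt C=\{z\in Z:\re z>\wt x-1\}$.

We obtain a smooth Jordan domain $\wt W\subset W'$ by shrinking $W^+$ to a thin neighborhood of its intersection with $\ol Z\cup\Rp\cup\gamma^+\cup\gamma^-$, stopping just short of the three tips. We do this so that, near $\ol C$ and for $x+3\le\re z\le x+5$, the domain $\wt W$ is the strip $|\im z|<\delta_2$. We also pinch it so that it coincides with $Z$ for $|\re z-\wt x-4|\le1/2$, and contains the rest of $\ol Z$.

Near each end arc of $\xi$, the map $\wt f$ sends $V^-$ to one side of the real axis. So, at each end, one of the two segments from $\wt x+4$ to $\wt x+4\pm i\wt\delta$ lifts to an arc that runs from $\xi$ into $V^-$. Remove these two arcs from
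\[\big(V^-\cap\wt f^{-1}(\wt W)\big)\cup Z,\]
take the component containing $0$, and round its corners. Call the result $\wt V$. The closure of the part of $\partial\wt V$ that is mapped into $\wt W$ is a single arc $\wt\sigma$. It runs along one of the removed arcs, along $\xi$, around $Z$, along $\xi$ again, and along the other removed arc. We may assume that it contains no critical point.

Let $\wt T$ consist of the points of $T'$ outside $\ol{W^+}$, the three points where $\Rp$ and $\gamma^\pm$ leave $\wt W$, and two points of $\partial\wt W$ just above and below the real one. We check that these objects form a model, with $\wt K=\ol{D(0,x)}$.

First consider a critical value $w\in\ol{\wt W}$ of $\wt f$ on $\ol{V^-}$. It is close to $S$. By (M3) and the choice of $Y_0$, $\delta_1$, and $\delta_2$, it lies in
\[Y_0\cup\{z\in Z:\re z<x+5\}.\]
This set is connected, contains $0$, is mapped into $\D$, and is far from $\wt C$. In particular, $w\notin\partial\wt W$, so $\wt V$ is a smooth Jordan domain. The critical points in $\ol Z$ are mapped into $\D$. The image of $\wt\sigma$ lies in the union of a small neighborhood of $\ol\D$, the segment $[1,\wt x+4]$, and the part of $\ol Z$ near $\wt x+4$. Together with (1), this gives (M1)--(M3).

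An orbit in $\ol{\wt V}\setminus\D$ avoids $\ol Z$, so (M4) follows from (4).

For (M5), each point of $\wt T$ either lies in $T'$ or is joined to $T'$ by a short arc outside $\ol{\wt W}$. We lift these arcs and apply (2), noting that the ends of $\xi$ have been cut off. This gives exits from the preimages of $\wt T$. From $\wt x+2\pm i\wt\delta$, we run backwards in $\wt W\setminus\ol Z$ to $\gamma^\pm$ and then use (3). From $\wt x+7\pm i\wt\delta$, we run forwards, through the two extra points of $\wt T$, and on to $\infty$ beside the real axis.

Property (ii) and the second part of (iii) follow from (1) and \eqref{ChooseE}. It remains to obtain (iv), by choosing $\wt\delta$; note that $\wt f$ and $V^-$ do not depend on it. By (4) and Lemma~\ref{Thin}, there is $n$ such that the points that stay in $\ol{V^-}\setminus\D$ for $n$ iterates form a set of content less than $\varepsilon/2$. Every other point of $\wt C^*$ lies in
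\[\bigcup_{j=0}^{n}\wt f^{-j}\big([\wt x-1,\wt x+10]\times[-\wt\delta,\wt\delta]\big).\]
As $\wt\delta\to0$, these compact sets decrease to a set of finite length. So their content is less than $\varepsilon/2$ for small $\wt\delta$, and the proof is complete.
\end{proof}

\section{An example of a model}
To start the induction we need one model. In the following example the repeller $\Lambda$ is empty.

\begin{example}\label{First}
Let $K=\ol\D$, $x=10$, and $\delta=1/2$. Let $V_*$ be the union of $D(0,2)$ and $(0,20)\times(-\delta,\delta)$, with its corners rounded, and let $C=\{z\in V_*:\re z>9\}$. Let $W$ be a slightly larger smooth Jordan domain. We take it to contain $\ol{V_*}$, except for a short segment around $14+i/2$ along which the two boundaries coincide.

Let $s$ be a short arc in $W$ that leaves $\ol{V_*}$ at $2i$. Let $s^*$ be a smooth arc that begins along $s/100$, runs in $\D$ to $1$, follows the real axis almost to $14$, and then turns upwards and crosses $\partial W$ at $14+i/2$. Apply Lemma~\ref{Teeth} to $z/100$ on $\ol{V_*}$, and then apply Runge's theorem. We obtain a polynomial $f$ with $f(\ol{V_*})\subset\D$ and $f'\neq0$ on $\ol{V_*}$, together with an arc close to $s$ that leaves $\ol{V_*}$ and that $f$ maps univalently along $s^*$.

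Form $V$ by attaching a thin tooth to $V_*$ along this arc, ending in a short arc that is mapped into $\partial W$ near $14+i/2$. Let $\sigma$ be the closure of the rest of $\partial V$. Then $f(V)\subset V_*\subset B$, and (M1)--(M3) hold. Since $f^2(\ol V)\subset\D$, condition (M4) is vacuous.

Finally, let $T$ consist of the point of $\partial W$ on $\Rp$ and the four points of $\partial W$ with real part $12$ or $17$. No point of $\ol V$ is mapped to $T$, and vertical rays provide the exits in (M5).
\end{example}

\end{document}
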